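\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\zoo}{\{0,1\}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CL}{\mathrm{CLIQUE}}
\newcommand{\NEST}{\mathrm{NEST}}
\newcommand{\OR}{\mathrm{OR}}
\DeclareMathOperator*{\Exp}{\mathbf{E}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{The Approximate Degree of the Clique Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sherstov (STOC 2022) constructed, for every $\delta>0$, a constant-width DNF formula in $N$ variables with approximate degree $\Omega(N^{1-\delta})$. We show that the formula for ``the graph contains a $k$-clique'' already has this property, and that the loss in the exponent disappears once $k$ is polylogarithmic. Specifically, for all $2\le k\le n/2$, the $k$-clique function on $n$-vertex graphs has approximate degree $\Omega(n^{2-C/k^{c}})$, where $c,C>0$ are absolute constants. In more detail:
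\begin{enumerate}
\item Cliques of constant size $k=O(\delta^{-2.71})$ require degree $\Omega(n^{2-\delta})$, even for error polynomially close to $1/2$.
\item For $\log^{O(1)}n\le k\le n/2$, the approximate degree is $\Theta(n^2)$, which is linear in the number of variables.
\item The same bounds hold for the bounded-error quantum communication complexity of deciding whether two graphs have a common $k$-clique.
\end{enumerate}
The proof combines a short new method for amplifying approximate degree with a dense graph whose large induced matchings evade every small set of edges.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{$\epsilon$-approximate degree} of $f\colon\zoo^N\to\zoo$, written $\deg_\epsilon(f)$, is the least degree of a real polynomial that is within $\epsilon$ of $f$ at every point. It never exceeds $N$. Lower bounds on it imply lower bounds on quantum query complexity~\cite{BBCMW} and on communication complexity~\cite{She11}.

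A long line of work asks how large this quantity can be for DNF formulas. Nisan and Szegedy~\cite{NS} proved the bound $\Omega(\sqrt N)$ for the OR function. Aaronson and Shi~\cite{AS} reached the exponent $2/3$ with element distinctness, and Bun, Kothari, and Thaler~\cite{BKT} approached $3/4$ with $k$-distinctness. Bun and Thaler~\cite{BT} obtained $\Omega(N^{1-\delta})$ for formulas of polylogarithmic width. Finally, Sherstov~\cite{She22} obtained $\Omega(N^{1-\delta})$ for monotone formulas of constant width, and hence of polynomial size.

Sherstov's formulas are built for the purpose by an iterated encoding. The bound on their width that his proof supplies is $\exp(\Theta(\log^2(1/\delta)))$, and the degree stays a polynomial factor below $N$. We strengthen his theorem in all three respects. We prove it for the most familiar monotone DNF formula, we make the dependence on $1/\delta$ polynomial, and we extend the bound to growing widths, where it becomes optimal.

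\subsection{Approximate degree of the clique function}
Let $\CL_{n,k}$ be the function of $N=\binom n2$ edge variables given by
\[
\CL_{n,k}(x)=\bigvee_{S\subseteq[n],\,|S|=k}\;\;\bigwedge_{\{u,v\}\subseteq S}x_{\{u,v\}}.
\]
This is a monotone DNF formula of width $\binom k2$ and size $\binom nk$.

\begin{thm}[Main result]\label{thm:main}
There are absolute constants $c,C>0$ such that for all integers $n,k$ with $2\le k\le n/2$,
\[
\deg_{1/3}(\CL_{n,k})\ge c\,n^{2-C/k^{c}}.
\]
\end{thm}

Taking $k$ to be a large constant recovers the main theorem of~\cite{She22}. For constant $k$, we know of no earlier bound on the approximate degree of $\CL_{n,k}$ beyond the $\Omega(n)$ that follows from OR. Gilani and Zhou~\cite{GZ} recently proved lower bounds on its \emph{quantum query complexity}, with exponents that tend to $2$. Such bounds do not carry over to approximate degree, which can be polynomially smaller~\cite{Amb}.

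Theorem~\ref{thm:main} combines two results, one for small cliques and one for large cliques.

\subsection{Small cliques and large-error approximation}

\begin{thm}\label{thm:small}
There is an absolute constant $A$ with the following property. Fix $C\ge1$ and let $n$ be large enough in terms of $C$. If $1/\sqrt{\log n}\le\delta\le1$ and $A(C/\delta)^{2.71}\le k\le n/2$, then
\[
\deg_{\frac12-\frac1{n^C}}(\CL_{n,k})\ge n^{2-\delta}.
\]
\end{thm}

This subsumes the large-error result~\cite[Theorem~1.2]{She22}. The bound is proved for a restriction of $\CL_{n,k}$ that is a monotone DNF formula of width $O((C/\delta)^{2.71})$. A polynomial dependence on $1/\delta$ is necessary, because formulas of constant width $w$ have approximate degree $O(N^{w/(w+1)})$~\cite{She20}.

\subsection{Large cliques}

\begin{thm}\label{thm:large}
There is an absolute constant $A'$ such that for $\log^{A'}n\le k\le n/2$,
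\[
\deg_{1/3}(\CL_{n,k})=\Theta(n^2).
\]
\end{thm}

Thus the clique formula of polylogarithmic width has approximate degree $\Omega(N)$, with no logarithmic loss. The lower end of the range is correct up to the value of $A'$. Indeed, Chen et al.~\cite[Theorem~8]{CFPS} prove the upper bound $O(N^{w/(w+1)})$ for growing $w$ as well, so that linear degree requires width $\Omega(\log N)$.

\subsection{Quantum communication complexity}
Let $\CL^\cap_{n,k}$ be the problem in which two players each hold a graph on $[n]$ and must decide whether the intersection of their graphs has a $k$-clique. Write $Q^*_\epsilon$ for $\epsilon$-error quantum communication complexity with prior entanglement.

\begin{thm}\label{thm:cc}
One has $Q^*_{1/3}(\CL^\cap_{n,k})=\Omega(n^{2-\delta})$ in the setting of Theorem~\ref{thm:small}, and $Q^*_{1/3}(\CL^\cap_{n,k})=\Theta(n^2)$ in the setting of Theorem~\ref{thm:large}.
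\end{thm}

\subsection{What remains open}
The ideal strengthening of Sherstov's theorem would be a DNF formula of \emph{polynomial size} with approximate degree $\Omega(N)$. We neither prove nor refute this. The formulas in Theorem~\ref{thm:large} have quasipolynomial size at best. We also do not determine the least clique size that forces degree $n^{2-\delta}$. It is $O(\delta^{-2.71})$ by Theorem~\ref{thm:small}, and $\Omega(1/\delta)$ by the $\tilde O(n^{2-2/k})$-query algorithm of~\cite{MSS}. Finally, we treat only two-sided approximation and do not extend the one-sided results of~\cite{She22}.

\subsection{Previous approaches}
The proofs in~\cite{BT,She22} apply a hardness amplification step repeatedly, each time shrinking the gap between the degree and the input length. We keep that outline. Their steps are driven by a dual polynomial for OR, followed by a correction that removes inputs of large Hamming weight. Ours is driven by the small-range distributions of Zhandry~\cite{Zha}, which descend from the collision lower bound~\cite{AS}.

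\subsection{Our proof}
\subsubsection*{Nested collisions}
Our basic problem asks for $2^L$ entries of a list that collide in pairs, whose pairs collide in pairs, and so on. This is the pattern of Wagner's generalized birthday algorithm~\cite{Wag}. Suppose that a bounded polynomial responds only weakly to any batch of planted level-$j$ collisions that exceeds a $g$ fraction of the available room. We show that the same is then true at level $j+1$, with roughly $g^{3/2}$ in place of $g$. After $O(\log(1/\delta))$ levels, a polynomial of degree $N^{1-\delta}$ cannot detect a single planted collision. Splitting numbers into digits, in the spirit of~\cite{ALW}, turns the problem into clique detection and gives Theorem~\ref{thm:small}.

\subsubsection*{Removing the logarithmic losses}
With $O(\log\log N)$ levels we get degree $N/\log^{O(1)}N$. A layer of secret sharing, arranged as in the distance amplification of Alon, Edmonds, and Luby~\cite{AEL}, improves this to $\Omega(N)$.

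The remaining difficulty is specific to cliques. A clique that reads $w$ input edges also contains all the other pairs among their endpoints. The obvious remedy is to use $w$ disjoint copies of the vertex set, but this loses a factor of $w^2$. Instead, we place the input on a \emph{dense} bipartite graph and read it along an induced matching. Alon, Moitra, and Sudakov~\cite{AMS} showed that dense graphs can be covered by large induced matchings. We need more: every small constant fraction of the edges must be evaded by almost all of the matchings. We obtain this by combining their geometric idea with the inner product graph. Each matching then carries its own instance of the hard problem, and a polynomial of degree $o(n^2)$ sees too few of the instances to compute their OR.

\section{Preliminaries}

\subsection{General notation}
We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. Expectations over a finite set are uniform. The \emph{mass} of a linear combination is the sum of the absolute values of its coefficients. We use Hoeffding's and Chebyshev's inequalities, as well as Lindsey's lemma: for all $u,v\colon\FF_2^r\to[-1,1]$,
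\[
\Bigl|\Exp_{a,b}u(a)v(b)(-1)^{\langle a,b\rangle}\Bigr|\le2^{-r/2}.
\]

\subsection{Polynomial approximation}
Let $\Sigma$ be a finite alphabet. A real function on $\Sigma^N$ has \emph{degree at most $d$} if it is a sum of functions that each depend on at most $d$ coordinates. For $\Sigma=\zoo$ this is the usual notion. We express lower bounds through bounded indistinguishability~\cite{BIVW}.

\begin{defn}
A function $f\colon\Sigma^N\to\zoo$ is \emph{$(d,\eta)$-hard} if there are distributions $\mu_0,\mu_1$ on $\Sigma^N$ that have the same marginal on every set of at most $d$ coordinates and satisfy $\Pr_{\mu_u}[f\ne u]\le\eta$ for $u=0,1$.
\end{defn}

\begin{lem}\label{lem:dual}
Let $f\colon\Sigma^N\to\zoo$ and $d\ge0$.
\begin{enumerate}
\item If $f$ is $(d,\eta)$-hard, then $\deg_\epsilon(f)>d$ for all $\epsilon<\frac12-\eta$.
\item Let $\nu_0,\nu_1$ be distributions with $\Pr_{\nu_u}[f\ne u]\le\eta$. Suppose that $|\Exp_{\nu_1}P-\Exp_{\nu_0}P|\le\eta$ for every $P\colon\Sigma^N\to[-1,1]$ of degree at most $d$. Then $f$ is $(d,2\eta)$-hard.
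\end{enumerate}
\end{lem}

\begin{proof}
(i) An $\epsilon$-approximant has mean at most $\eta+\epsilon<1/2$ under $\mu_0$ and mean greater than $1/2$ under $\mu_1$.

(ii) By the Hahn--Banach theorem, there is $\rho\colon\Sigma^N\to\mathbb R$ with $\|\rho\|_1\le\eta$ such that $\nu_1-\nu_0-\rho$ is orthogonal to all functions of degree at most $d$. Split $\rho=\rho_+-\rho_-$ into its positive and negative parts. These have equal $\ell_1$ norm, by orthogonality to constants. Normalize $\nu_0+\rho_+$ and $\nu_1+\rho_-$ to obtain $\mu_0$ and $\mu_1$.
\end{proof}

\begin{fact}[Nisan and Szegedy~\cite{NS}]\label{fact:or}
$\deg_{2/5}(\OR_Y)=\Omega(\sqrt Y)$.
\end{fact}

\begin{fact}[Sherstov~{\cite[Theorem~1.1]{She11}}]\label{fact:pm}
For $f\colon\zoo^t\to\zoo$, let $F(x,y)=f(\dots,\bigvee_{i=1}^4(x_{e,i}\wedge y_{e,i}),\dots)$, where $e$ ranges over $[t]$. Then $Q^*_{1/6}(F)\ge\frac14\deg_{1/3}(f)-2$.
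\end{fact}

\subsection{Interpolation}
Zhandry~\cite{Zha} proved an inequality of the following kind without the logarithmic factor. The weaker form suffices for us and has a short proof.

\begin{lem}\label{lem:interp}
For every integer $r\ge1$, there are positive integers $J_1,\dots,J_r$ and reals $\omega_1,\dots,\omega_r$ with $\sum_t|\omega_t|\le50r^3(1+\ln r)$ such that
\[
p'(0)=\sum_{t=1}^r\omega_t\,p(1/J_t)
\]
for every polynomial $p$ of degree at most $r$ with $p(0)=0$.
\end{lem}

\begin{proof}
Put $H=1+\ln r$, $y_t=2r^3H/t^2$, and $J_t=\lfloor y_t\rfloor$. For $u\ne t$ we have $|y_t-y_u|\ge2H|t-u|$, and therefore
\[
|J_t-J_u|\ge|y_t-y_u|-1\ge|y_t-y_u|\exp\Bigl(-\frac1{H|t-u|}\Bigr).
\]
Lagrange interpolation of $p(\theta)/\theta$ at the points $1/J_t$ gives the claimed formula with $\omega_t=J_t\prod_{u\ne t}J_t/(J_t-J_u)$. Since $\sum_{u\ne t}1/|t-u|\le2H$,
\[
|\omega_t|\le e^2y_t\prod_{u\ne t}\frac{u^2}{|u^2-t^2|}
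=e^2y_t\cdot\frac{2\,(r!)^2}{(r-t)!\,(r+t)!}\le2e^2y_t.
\]
Summing over $t$ completes the proof.
\end{proof}

\subsection{Secret sharing}
A \emph{sharing} of a bit $x$ is a uniformly random tuple of bits, of a prescribed length, whose XOR is $x$. Its entries are called \emph{shares}.

For each $\ell$, fix a matrix in $\FF_2^{\ell\times4\ell}$ in which every nontrivial combination of rows has weight greater than $0.4\ell$. A random matrix fails with probability at most $2^\ell e^{-1.28\ell}<1$, so such a matrix exists. Following Ozarow and Wyner~\cite{OW}, we \emph{encode} a string in $\FF_2^\ell$ by a uniformly random preimage under this matrix.

A \emph{binned encoding} of a string $x$ is produced as follows. Take one or more independent sharings of each bit of $x$. Put the shares in prescribed slots of \emph{bins} of $\ell$ bits each, and fill unused slots with zeros. Then encode the bins independently.

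\begin{lem}\label{lem:bins}
For every set $I$ of at most $D$ coordinates of a binned encoding, there is a set of at most $3D/\ell$ bins, called open, with the following property. Call a bit of $x$ exposed if one of its sharings lies entirely in open bins. Then the distribution of the coordinates in $I$ depends only on the exposed bits.
\end{lem}

\begin{proof}
Declare a bin open if $I$ has more than $0.4\ell$ coordinates in its encoding. In any other bin, no nonzero vector of the row space is supported on $I$. The coordinates of $I$ in that bin are therefore uniform, whatever the bin contains. It remains to note that a proper subset of the shares in a sharing is uniform, whatever the shared bit is.
\end{proof}

\subsection{Templates}
A \emph{$k_0$-template} is a graph $H$ in which some vertices are designated as \emph{columns} and some edges as \emph{variable}, subject to two conditions:
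\begin{enumerate}
\item every variable edge has exactly one column as an endpoint;
\item no $k_0$-clique of $H$ has two variable edges at the same column.
\end{enumerate}
The other edges are \emph{fixed}. The function $\CL_H$ takes one bit for each variable edge. It is true if and only if the fixed edges and the selected variable edges together contain a $k_0$-clique. By (i) and (ii), it is a monotone DNF formula of width at most $k_0$.

\begin{lem}\label{lem:template}
Let $H$ be a $k_0$-template with at most $n/8$ vertices, and let $2\le k_0\le k\le n/2$. Then $\deg_\epsilon(\CL_{n,k})\ge\deg_\epsilon(\CL_H)$ for all $\epsilon$, and
\[
Q^*_{1/6}(\CL^\cap_{n,k})\ge\tfrac14\deg_{1/3}(\CL_H)-2.
\]
\end{lem}

\begin{proof}
Given a graph on at most $n/2$ vertices, add $k-k_0$ vertices adjacent to everything, and then add isolated vertices up to a total of $n$. The new graph has a $k$-clique if and only if the old one has a $k_0$-clique. Hence $\CL_H$ is a restriction of $\CL_{n,k}$.

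For the second claim, replace each column of $H$ by four pairwise nonadjacent copies. Give all copies of the fixed edges to both players. Give the $i$-th copy of a variable edge $e$ to the first player if $x_{e,i}=1$, and to the second player if $y_{e,i}=1$. By (ii), a copy can be chosen independently for each variable edge of a clique. So the intersection has a $k_0$-clique if and only if $\CL_H(\dots,\bigvee_i(x_{e,i}\wedge y_{e,i}),\dots)=1$. Pad as before and apply Fact~\ref{fact:pm}.
\end{proof}

\section{Induced matchings}\label{sec:matchings}

An \emph{induced matching} in a bipartite graph is a sequence of pairs $(\alpha_i,\beta_i)$ such that $(\alpha_i,\beta_j)$ is an edge if and only if $i=j$. This section proves the following theorem, which is needed only for large cliques.

\begin{thm}\label{thm:matchings}
There is an absolute constant $c_0>0$ such that the following holds for every integer $w\ge2$. There is a bipartite graph $\Gamma$ with $T\le w^{O(1)}$ vertices on each side, and induced matchings $\mathcal M_1,\dots,\mathcal M_Y$ of equal size, where $w\le Y\le w^{O(1)}$. Each matching is partitioned into $w$ nonempty groups. For every set $S$ of at most $c_0T^2$ edges, at most $Y^{1/3}$ of the matchings have a group contained in $S$.
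\end{thm}

Throughout the section, $m=\lceil C_0\log w\rceil$ for a large absolute constant $C_0$.

\subsection{Short matchings that evade small sets}
Let $\Gamma_1$ have vertex set $\FF_2^{3m}$ on each side, with $(a,b)$ an edge if and only if $\langle a,b\rangle=1$.

\begin{lem}\label{lem:ip}
There is a random induced matching $(a_i,b_i)_{i\in[m]}$ in $\Gamma_1$ with the following property. For every function $\phi$ from the edges of $\Gamma_1$ to $[0,1]$ with mean at most $1/4$,
\[
\Exp\prod_{i=1}^m\phi(a_i,b_i)=O(m2^{-m}).
\]
\end{lem}

\begin{proof}
Choose a uniformly random basis $u_1,\dots,u_{3m}$, with dual basis $u_1^*,\dots,u_{3m}^*$. Then choose, uniformly and independently,
\[
a_i\in u_i+\operatorname{span}\{u_{m+1},\dots,u_{2m}\},\qquad
b_i\in u_i^*+\operatorname{span}\{u^*_{2m+1},\dots,u^*_{3m}\}.
\]
We have $\langle a_i,b_j\rangle=1$ if and only if $i=j$. Let $\Phi_i$ be the expectation of $\phi(a_i,b_i)$ given the basis. The quantity to be bounded is $\Exp\prod_i\Phi_i$.

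Let $\bar\phi$ be the mean of $\phi$. Define $\psi=\phi-\bar\phi$ on edges and $\psi=0$ on nonedges. Then
\[
\Exp(\Phi_i-\bar\phi)^2=\Exp\psi(a,b)\psi(a',b'),
\]
where $(a,b)$ and $(a',b')$ are two samples of $(a_i,b_i)$ that are independent given the basis. Except with probability at most $2^{1-m}$, the quadruple $(a,a',b,b')$ lies in the set $O$ defined by
\[
a\ne a',\qquad b\ne b',\qquad\langle a,b\rangle=\langle a,b'\rangle=\langle a',b\rangle=\langle a',b'\rangle=1.
\]
The general linear group, acting dually on the two sides, is transitive on $O$. To see this, take a quadruple in $O$ and choose $v$ with $\langle v,b\rangle=0$ and $\langle v,b'\rangle=1$. Extend $a+a'$ to a basis of $\{b,b'\}^\perp$ and append $a$ and $v$. In the resulting basis and its dual, the quadruple has fixed coordinates. Our distribution is invariant under the group, so it is uniform when conditioned on $O$.

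The set $O$ has density $\Omega(1)$ among all quadruples, and the quadruples with $a=a'$ or $b=b'$ have density $O(2^{-3m})$. It follows that $\Exp(\Phi_i-\bar\phi)^2=O(2^{-m}+|E|)$, where
\[
E=\Exp_{a,a',b,b'\in\FF_2^{3m}}\psi(a,b)\psi(a',b')\bigl(1-(-1)^{\langle a,b'\rangle}\bigr)\bigl(1-(-1)^{\langle a',b\rangle}\bigr).
\]
Multiply out the parentheses. The first term vanishes because $\psi$ has mean zero. Each of the other three is at most $2^{-3m/2}$ in absolute value, by Lindsey's lemma after fixing $(a',b)$ or $(a,b')$. Chebyshev's inequality now gives $\Pr[\Phi_i>1/2]=O(2^{-m})$. Hence $\Exp\prod_i\Phi_i\le2^{-m}+O(m2^{-m})$.
\end{proof}

\subsection{Long matchings}
Let $\Gamma_2$ have vertex set $\{-1,1\}^m$ on each side, with $(x,y)$ an edge if and only if $\sum_tx_ty_t\ge-m/4$. The next lemma is a probabilistic variant of the geometric construction in~\cite{AMS}.

\begin{lem}\label{lem:ams}
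There is a random sequence of $w$ pairs, each uniformly distributed on $\{-1,1\}^m\times\{-1,1\}^m$, that is an induced matching in $\Gamma_2$ with probability at least $1-w^2e^{-m/32}$.
\end{lem}

\begin{proof}
We generate the pairs $(x^h,y^h)$, $h\in[w]$, independently in each coordinate $t$. With probability $1/2$, pick one uniform sign $z$ and set $(x^h_t,y^h_t)=(z,-z)$ for all $h$. Otherwise, pick independent uniform signs $z_h$ and set $(x^h_t,y^h_t)=(z_h,z_h)$. Each pair is uniform. The product $x^h_ty^{h'}_t$ has mean $0$ if $h=h'$ and mean $-1/2$ otherwise. Apply Hoeffding's inequality to each of the $w^2$ choices of $(h,h')$.
\end{proof}

\subsection{Combining the two graphs}
\begin{proof}[Proof of Theorem~\ref{thm:matchings}]
Let $\Gamma_0$ be the tensor product of $\Gamma_1$ and $\Gamma_2$. Thus $(a,x)$ and $(b,y)$ are adjacent if and only if $(a,b)\in\Gamma_1$ and $(x,y)\in\Gamma_2$. Each side has $T_0=2^{4m}$ vertices. Sample $(a_i,b_i)_{i\in[m]}$ by Lemma~\ref{lem:ip}. Independently for each $i$, sample $(x^{i,h},y^{i,h})_{h\in[w]}$ by Lemma~\ref{lem:ams}. Put
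\[
e_{i,h}=\bigl((a_i,x^{i,h}),(b_i,y^{i,h})\bigr),
\]
and let the $h$-th group be $\{e_{i,h}:i\in[m]\}$. With probability at least $1-mw^2e^{-m/32}\ge1/2$, these $mw$ pairs form an induced matching in $\Gamma_0$. We condition on this event.

Let $S$ be a set of at most $T_0^2/10$ edges of $\Gamma_0$. Define $\phi(a,b)$ as the fraction of all $(x,y)$ for which $((a,x),(b,y))\in S$. Since $\Gamma_1$ has density at least $0.4$, the mean of $\phi$ on its edges is at most $1/4$. A given group therefore lies in $S$ with probability at most
\[
2\Exp\prod_i\phi(a_i,b_i)\le2^{-m/2},
\]
where the factor $2$ accounts for the conditioning.

Now let $\Gamma$ be the disjoint union of $60$ copies of $\Gamma_0$. Put $T=60T_0$, $c_0=1/36000$, and $Y=2^{27m}$. Sample a matching independently in each copy and take the union, merging the groups that have the same index. Let $\mathcal M_1,\dots,\mathcal M_Y$ be independent samples of this kind.

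Fix a set $S$ of at most $c_0T^2=T_0^2/10$ edges. A given $\mathcal M_\tau$ has a group in $S$ with probability at most $w2^{-30m}\le1/(2Y)$. So the probability that at least $Y^{1/3}=2^{9m}$ of them do is at most $2^{-2^{9m}}$. There are at most $2^{T^2}=2^{3600\cdot2^{8m}}$ sets $S$, and a union bound completes the proof.
\end{proof}

\section{Hardness amplification}\label{sec:amp}

\subsection{Nested collisions}
Fix integers $L,b\ge1$, the group $\GG=\FF_2^b$, and a nonzero element $\gamma\in\GG$. Our alphabet is $\Sigma=\GG^L$, and we call the $L$ components of a symbol its \emph{fields}.

We define validity for sequences of $2^j$ symbols, $0\le j\le L$, by recursion. A single symbol is always \emph{valid}. For $j\ge1$, a sequence is \emph{valid} if both of its halves are valid and the $j$-th fields of its symbols sum to $\gamma$. The \emph{value} of a sequence of $2^j$ symbols is the element of $\GG^{L-j}$ obtained by summing each of the fields $j+1,\dots,L$.

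Define $\NEST_{N,L,b}\colon\Sigma^N\to\zoo$ to be true on $x$ if and only if $(x_{p_1},\dots,x_{p_{2^L}})$ is valid for some positions $p_1,\dots,p_{2^L}\in[N]$, not necessarily distinct.

\begin{thm}\label{thm:nest}
There is an absolute constant $c_1>0$ with the following property. Let $N\ge2$, $0<\eta\le1/N$, and $2^b\ge LN^2/\eta$. Put
\[
d=\frac{c_1N\,\eta^{(2/3)^L}}{2^L\log^4N}.
\]
If $d\ge1$, then $\NEST_{N,L,b}$ is $(d,2\eta)$-hard.
\end{thm}

\subsection{Planted states}
We work in the real polynomial ring with one commuting indeterminate $[s]$ for each $s\in\Sigma$. A monomial is a multiset of symbols, and we call its cardinality its \emph{size}. A \emph{state} is a convex combination of monomials of the same size, that is, a random multiset. The product of two states is the union of independent samples.

Let $X_j(s)$ be the state given by a uniformly random valid sequence of length $2^j$ and value $s\in\GG^{L-j}$. Thus $X_0(s)=[s]$ and
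\[
X_{j+1}(s)=\Exp_{y\in\GG^{L-j}}X_j(y)\,X_j(y+(\gamma,s)).
\]
Define
\[
U_j=\Exp_sX_j(s),\qquad W_j(s)=X_j(s)-U_j,\qquad V_j(z)=\Exp_yW_j(y)W_j(y+z).
\]
Since $\Exp_sW_j(s)=0$, we have $\Exp_zV_j(z)=0$. For the same reason, $V_j(z)$ is the difference of the two states $\Exp_yX_j(y)X_j(y+z)$ and $U_j^2$. In particular,
\begin{equation}\label{eq:XV}
X_{j+1}(s)=U_j^2+V_j(\gamma,s),\qquad W_{j+1}(s)=V_j(\gamma,s)-\Exp_{s'}V_j(\gamma,s').
\end{equation}
Put $M=\lfloor N/2^{L+1}\rfloor$. The hypothesis $d\ge1$ ensures that $M\ge2$. The \emph{background} below level $j$ is the state
\[
B_j=U_0^MU_1^M\cdots U_{j-1}^M,\qquad B_0=1.
\]

Fix $P\colon\Sigma^N\to[-1,1]$ of degree at most $d$. For a monomial of size $N$, let $\Lambda$ be the average of $P$ over all orderings of the multiset, and extend $\Lambda$ linearly. Then $|\Lambda|\le1$ on states of size $N$. In an expression $\Lambda(\xi\sigma)$, the letter $\sigma$ stands for an arbitrary state that brings the total size to $N$. A claim about such an expression is vacuous if $\xi$ has size greater than $N$.

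\begin{defn}
For $g>0$, level $j$ is \emph{$g$-bounded} if
\[
|\Lambda(B_j\,W_j(s_1)\cdots W_j(s_i)\,\sigma)|\le g^i
\]
for all integers $i\ge gM$ and all $s_1,\dots,s_i$ and $\sigma$.
\end{defn}

Level $0$ is $g$-bounded whenever $gM>d$. Indeed, once the ordering is fixed, each factor $W_0(s_a)$ puts a signed measure with total zero on its own coordinate. If $i>d$, then a function of at most $d$ coordinates ignores one of these coordinates and contributes zero.

\subsection{The amplification step}
Let $\kappa=C_1\log^2M$ for a large absolute constant $C_1$.

\begin{lem}\label{lem:step}
Suppose that level $j<L$ is $g$-bounded, where $g\le1/2$. Put $g'=\kappa g^{3/2}$. Then for all $i\ge g'M$ and all $z_1,\dots,z_i$ and $\sigma$,
\begin{equation}\label{eq:step}
|\Lambda(B_{j+1}\,V_j(z_1)\cdots V_j(z_i)\,\sigma)|\le(g'/2)^i.
\end{equation}
In particular, level $j+1$ is $g'$-bounded.
\end{lem}

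\begin{proof}
The last sentence follows from \eqref{eq:XV} and \eqref{eq:step}. We drop the subscript $j$ from $X,U,W,V$.

Each $V(z_a)$ is an average of products of two factors $W$. So if $i\ge gM$, the left-hand side of \eqref{eq:step} is at most $g^{2i}\le(g'/2)^i$. From now on, assume that $i<gM$. Put
\[
K=\Bigl\lfloor\frac M{2i}\Bigr\rfloor\ge\frac M{4i},\qquad
r=\Bigl\lceil\frac{6gM\log M}{i}\Bigr\rceil\le\frac{7gM\log M}i,\qquad
\Delta=100r^3(1+\ln r).
\]

\begin{claim}\label{claim:split}
For every $z$, one can write $K^2\,V(z)\,U^{2K-2}=\rho-\zeta$, where all terms have size $2K\cdot2^j$ and:
\begin{enumerate}
\item $\rho$ is a combination of states with mass at most $\Delta$;
\item $\zeta$ is a combination of states with mass at most $\Delta M^2$;
\item $\zeta=\sum_{h>r}\zeta_h$, where $\zeta_h$ is a combination of terms $U^{2K-h}W(s_1)\cdots W(s_h)$ with mass at most $\Delta\binom{2K}h$.
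\end{enumerate}
\end{claim}

We first complete the proof of the lemma. Write $B_{j+1}=B_j\cdot(U^{2K-2})^i\cdot U^{M-i(2K-2)}$ and apply the claim to each $z_a$. This gives
\[
K^{2i}\,\Lambda(B_{j+1}V(z_1)\cdots V(z_i)\sigma)=\Lambda\Bigl(B_j\,\sigma'\prod_{a=1}^i(\rho^{(a)}-\zeta^{(a)})\Bigr)
\]
for some state $\sigma'$. Expand the product into $2^i$ terms, and consider a term with exactly $t$ factors $\zeta$.

If $tr<gM$, then $t<i/(6\log M)$. By (i) and (ii), the term contributes at most $\Delta^iM^{2t}\le(2\Delta)^i$ in absolute value.

If $tr\ge gM$, expand further by (i) and (iii). Every resulting product has at least $gM$ factors $W$, so $g$-boundedness applies. Since $r\ge4eKg$,
\[
\sum_{h>r}\binom{2K}hg^h\le\sum_{h>r}\Bigl(\frac{2eKg}h\Bigr)^h\le\sum_{h>r}2^{-h}\le1.
\]
Hence the term contributes at most $\Delta^i$.

Altogether, the left-hand side of \eqref{eq:step} is at most $(4\Delta/K^2)^i$. Finally, $i\ge g'M$ gives
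\[
\frac{4\Delta}{K^2}=O\Bigl(\frac{g^3M\log^4M}{i}\Bigr)=O\Bigl(\frac{g^3\log^4M}{g'}\Bigr)=O\Bigl(\frac{g'}{C_1^2}\Bigr).
\]
This is at most $g'/2$ when $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:split}]
For a positive integer $J$, choose $y_1,\dots,y_J\in\GG^{L-j}$ and a map $\varphi\colon[2K]\to[J]$, uniformly and independently. Define the state
\[
R(z,J)=\Exp\;\prod_{h=1}^KX(y_{\varphi(h)})\prod_{h=K+1}^{2K}X(y_{\varphi(h)}+z).
\]
Substituting $X=U+W$ gives
\[
R(z,J)=\sum_{I\subseteq[2K]}U^{2K-|I|}R_I(z,J),
\]
where $R_I$ is the expected product of the factors $W$ indexed by $I$.

Let $\theta=1/J$, and condition on the partition $\pi$ of $I$ into fibers of $\varphi$. A partition with $|\pi|$ blocks has probability $\theta^{|I|-|\pi|}\prod_{u=1}^{|\pi|-1}(1-u\theta)$. The conditional expectation does not depend on $J$, and it is zero if $\pi$ has a singleton block. Hence $R_I$ is a polynomial in $\theta$ of degree at most $|I|$, with coefficients in our ring. Moreover:
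\begin{itemize}
\item $R_\varnothing=1$, and $R_I=0$ if $|I|=1$;
\item $R_I=\theta V(0)$ if $I$ consists of two indices from the same half of $[2K]$;
\item $R_I=\theta V(z)$ if $I$ consists of one index from each half;
\item $R_I$ is divisible by $\theta^2$ if $|I|\ge3$.
\end{itemize}
Put $Z_I(J)=R_I(z,J)-\Exp_{z'}R_I(z',J)$. As a polynomial in $\theta$, it has no constant term. Its linear coefficient is $V(z)$ for the $K^2$ sets $I$ of the third kind, and zero for all other sets. With $J_t,\omega_t$ from Lemma~\ref{lem:interp}, define
\[
\rho=\sum_{t=1}^r\omega_t\Bigl(R(z,J_t)-\Exp_{z'}R(z',J_t)\Bigr),\qquad
\zeta=\sum_{t=1}^r\omega_t\sum_{|I|>r}U^{2K-|I|}Z_I(J_t).
\]
Since $r\ge2$, applying that lemma to each $Z_I$ with $|I|\le r$ gives $\rho-\zeta=K^2V(z)U^{2K-2}$. Properties (i) and (iii) hold because $2\sum_t|\omega_t|\le\Delta$. For (ii), recall that $V(z)$ is a difference of two states. So $\zeta=\rho-K^2V(z)U^{2K-2}$ is a combination of states with mass at most $\Delta+2K^2\le\Delta M^2$.
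\end{proof}

\subsection{Iterating the step}
\begin{proof}[Proof of Theorem~\ref{thm:nest}]
Let $\nu_0$ and $\nu_1$ be the distributions on $\Sigma^N$ obtained by randomly ordering the states
\[
B_L\,U_{L-1}^2\,U_0^{N'}\qquad\text{and}\qquad B_L\,X_L\,U_0^{N'},
\]
respectively, where $N'=N-M(2^L-1)-2^L\ge0$. Here $X_L$ takes no argument, since its value lies in the trivial group.

Put $g_j=\kappa^{-2}\eta^{(2/3)^{L-j}}$, so that $g_j\le1/2$ and $g_{j+1}=\kappa g_j^{3/2}$. If $c_1$ is small enough, then $g_0M>d$, and level $0$ is $g_0$-bounded. By Lemma~\ref{lem:step} and induction, level $L-1$ is $g_{L-1}$-bounded. Since $g_LM\le\eta N\le1$, we may apply \eqref{eq:step} with $j=L-1$ and $i=1$. In view of \eqref{eq:XV}, this gives
\[
\Bigl|\Exp_{\nu_1}P-\Exp_{\nu_0}P\Bigr|\le\eta.
\]
The function is true on the support of $\nu_1$. By Lemma~\ref{lem:dual}(ii), it remains to show that it is true under $\nu_0$ with probability at most $\eta$.

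Condition on the ordering. Then $\nu_0$ consists of independent, uniformly random valid sequences of lengths less than $2^L$, placed on disjoint sets of positions. Define a \emph{$j$-block} as the set of positions occupied by a dyadic interval of length $2^j$ in one of these sequences. For each $j$, the $j$-blocks are disjoint. The $0$-blocks are all the singletons, and there is no $L$-block.

The $(j+1)$-st fields are uniform subject only to summing to $\gamma$ on each $(j+1)$-block. Consider two distinct $j$-blocks whose union is not a $(j+1)$-block. The $(j+1)$-st fields sum to $\gamma$ on this union with probability $2^{-b}$. With probability at least $1-LN^2 2^{-b}\ge1-\eta$, this happens for no such pair and no $j<L$.

In that case, we claim that every valid sequence $(x_{p_1},\dots,x_{p_{2^j}})$ lists the positions of a $j$-block once each. This is clear for $j=0$. For the inductive step, the two halves of a valid sequence of length $2^{j+1}$ list $j$-blocks. These are distinct because $\gamma\ne0$, so their union is a $(j+1)$-block. Since there is no $L$-block, the function is false.
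\end{proof}

\subsection{Reaching linear degree}
A \emph{verifier} for $f\colon\zoo^N\to\zoo$ is a Boolean circuit $\mathcal V$ of fan-in at most $2$ such that
\[
f(x)=1\iff\exists\,p_1,\dots,p_w\in[N]\;\;\exists\,\xi:\quad\mathcal V(p_1,x_{p_1},\dots,p_w,x_{p_w},\xi)=1.
\]
Here the addresses $p_h$ are written in binary, and $\xi$ is a string of additional bits. We count inputs as gates, so that $w$ is at most the size of $\mathcal V$.

\begin{thm}\label{thm:linear}
For every large enough power of two $N$, there is an $(N/48,1/N)$-hard function $f\colon\zoo^N\to\zoo$ that has a verifier of size $\log^{O(1)}N$.
\end{thm}

\begin{proof}
Put $\lambda=\log N$, $s=\lambda^8$, $J=\lambda^{18}$, and $\ell=Js$. Choose the integer $\nu$ with $N/2<4\ell\,2^\nu\le N$, and let $N_1=J2^\nu$.

Let $f_1$ be the function on $N_1$ bits that reads its input as a list of $\lfloor N_1/(Lb)\rfloor$ symbols and applies $\NEST$, with $L=\lceil\log_{3/2}\lambda\rceil$ and $b=4\lambda$. Apply Theorem~\ref{thm:nest} with $\eta=1/(2N)$. We have $\eta^{(2/3)^L}\ge1/4$. We also have $2^L\le2\lambda^{1.71}$, because $\log_{3/2}2=1.7095\ldots$. So the degree in that theorem is $\Omega(N_1/(L\lambda^{6.71}))$. Any $d$ bits belong to at most $d$ symbols, and we conclude that $f_1$ is $(N_1/\lambda^7,1/N)$-hard.

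As in~\cite{AR}, choose shifts $h_{j,i}\in\FF_2^\nu$ for $j\in[J]$ and $i\in[s]$ such that
\begin{equation}\label{eq:bias}
\Bigl|\Exp_{j}(-1)^{\langle a,\,h_{j,i}+h_{j,i'}\rangle}\Bigr|\le\frac1s\qquad\text{for all }i\ne i'\text{ and }a\ne0.
\end{equation}
Random shifts fail with probability at most $s^22^\nu\cdot2e^{-J/(2s^2)}<1$.

Index the input bits of $f_1$ by $(p,j)\in\FF_2^\nu\times[J]$. We use a binned encoding whose bins are indexed by $\FF_2^\nu$. Bit $(p,j)$ has one sharing with $s$ shares, the $i$-th of which goes to bin $p+h_{j,i}$. Each bin receives $\ell$ shares, so the encoding has $4\ell2^\nu\le N$ bits. Pad it with zeros to length $N$.

Let $f$ decode the bins, add up the shares, and apply $f_1$. To verify $f$, guess the $2^L$ positions of a valid sequence, read all $s$ bins for each of its $2^LLb$ bits, decode, and check validity. This takes a circuit of size $\lambda^{O(1)}$, with the shifts and the decoding matrix hardwired.

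For hardness, encode the two distributions that witness the hardness of $f_1$. By Lemma~\ref{lem:bins}, a set of at most $N/48$ coordinates opens a set $S$ of bins of density $\alpha\le1/2$. For a uniform $(p,j)$, each of the $s$ events $p+h_{j,i}\in S$ has probability $\alpha$. By \eqref{eq:bias} and Parseval's identity, any two of them have covariance at most $\alpha(1-\alpha)/s$. The fraction of these events that occur therefore has variance at most $1/(2s)$. By Chebyshev's inequality, all of them occur with probability at most $2/s$. So at most $2N_1/s\le N_1/\lambda^7$ bits are exposed, and the two encoded distributions have the same marginal on the chosen coordinates.
\end{proof}

\section{Main results}

\subsection{Small cliques}

\begin{thm}\label{thm:small-template}
Fix $C\ge1$. For all large enough $n$ and all $\delta\in[1/\sqrt{\log n},1]$, there is a $k_0$-template $H$ on at most $n/8$ vertices with
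\[
\deg_{\frac12-\frac1{n^C}}(\CL_H)\ge n^{2-\delta}.
\]
Here $2\le k_0\le A(C/\delta)^{2.71}$ for an absolute constant $A$.
\end{thm}

\begin{proof}
Set
\[
L=\Bigl\lceil\log_{3/2}\frac{12C}\delta\Bigr\rceil,\quad
q=\Bigl\lceil\frac{\delta\log n}{20}\Bigr\rceil,\quad
t=\Bigl\lceil\frac{160C}\delta\Bigr\rceil,\quad
k_0=2^L(Lt+1).
\]
The bound on $k_0$ holds because $\log_{3/2}2<1.71$. Further set $b=qt$, $m=\lfloor n/(8k_04^q)\rfloor$, $N=m^2$, and $\eta=n^{-3C}$. Then $\eta\le1/N$ and $2^b\ge n^{8C}\ge LN^2/\eta$. The degree in Theorem~\ref{thm:nest} satisfies
\[
d\ge\frac{n^{2-\delta/5-\delta/4}}{\log^{O(1)}n}\ge n^{2-\delta}.
\]
By Lemma~\ref{lem:dual}(i), approximating $\NEST_{N,L,b}$ within $\frac12-n^{-C}$ requires degree greater than $n^{2-\delta}$.

Identify positions with pairs $(p',p'')\in[m]^2$. Split each field, and also $\gamma$, into $t$ digits in $\FF_2^q$. The template has $k_0$ parts, each an independent set.
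\begin{itemize}
\item For each $a\in[2^L]$, part $a$ has one vertex for each $p'\in[m]$.
\item For each $(a,j,h)\in[2^L]\times[L]\times[t]$, part $(a,j,h)$ consists of columns $(p'',u,v)\in[m]\times\FF_2^q\times\FF_2^q$. Let $I$ be the dyadic interval of length $2^j$ that contains $a$. If $a$ is the first element of $I$, we keep only the columns with $u=0$. If $a$ is the last, we keep only those in which $v$ is the $h$-th digit of $\gamma$.
\end{itemize}
Vertices in different parts are adjacent, with two exceptions. First, two columns with the same $a$ are nonadjacent if they disagree on $p''$. Second, suppose that $a$ and $a+1$ lie in the same dyadic interval of length $2^j$. Then a column in part $(a,j,h)$ and a column in part $(a+1,j,h)$ are nonadjacent if the $v$ of the former differs from the $u$ of the latter.

The variable edges are those between part $a$ and the parts $(a,j,h)$. This is a $k_0$-template with at most $k_0m4^q\le n/8$ vertices.

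Given $x\in\Sigma^N$, select the variable edge between $p'$ and a column $(p'',u,v)$ of part $(a,j,h)$ if and only if digit $h$ of field $j$ of $x_{(p',p'')}$ equals $u+v$. A $k_0$-clique has one vertex in each part. It amounts to a choice of $2^L$ positions, together with running sums which show that field $j$ sums to $\gamma$ on every dyadic interval of length $2^j$. So a $k_0$-clique exists if and only if $\NEST_{N,L,b}(x)=1$. Each variable edge depends on one symbol of $x$. Hence an approximant for $\CL_H$ gives an approximant for $\NEST_{N,L,b}$ with no larger degree or error.
\end{proof}

\subsection{Large cliques}

\begin{thm}\label{thm:large-template}
For all large enough $n$, there is a $k_0$-template $H$ on at most $n/8$ vertices with $2\le k_0\le\log^{O(1)}n$ and $\deg_{1/3}(\CL_H)=\Omega(n^2)$.
\end{thm}

\begin{proof}
\emph{Parameters.} Choose $w$ with $\log n\le w\le\log^{O(1)}n$ so that the verifier in Theorem~\ref{thm:linear} has size at most $w$ for all $N\le n^2$. Take $\Gamma$, $T$, $Y$, and $\mathcal M_1,\dots,\mathcal M_Y$ from Theorem~\ref{thm:matchings}. Let $n_1$ and $n_2$ be the largest powers of two with $Tn_1\le n/32$ and $8TYn_2\le n/32$. Put $N=n_1n_2$, so that
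\begin{equation}\label{eq:size}
T^2YN=\Omega(n^2).
\end{equation}
Let $f\colon\zoo^N\to\zoo$ be given by Theorem~\ref{thm:linear}, with distributions $\mu_0,\mu_1$ and verifier $\mathcal V$. By adding unused inputs, we may assume that $\mathcal V$ has exactly $w$ addresses. We write an address as $p=(p',p'')\in[n_1]\times[n_2]$.

\smallskip
\emph{Encoding.} We give a binned encoding of $Y$ inputs $x^1,\dots,x^Y$ to $f$. There is a bin $(e,p)$ of $Y$ bits for each edge $e$ of $\Gamma$ and each address $p$. The bit $x^\tau_p$ has one sharing for each group of $\mathcal M_\tau$. That sharing has one share for each edge $e$ in the group, stored in slot $\tau$ of bin $(e,p)$. Let $z_{e,p}\in\zoo^{4Y}$ be the encoding of bin $(e,p)$.

\smallskip
\emph{Data vertices.} For each left vertex $\alpha$ of $\Gamma$, the template has a part $\alpha$ whose vertices are labeled by $p'\in[n_1]$. For each right vertex $\beta$ and each $t\in[4Y]$, it has a part $(\beta,t)$ of columns labeled by $(p'',v)\in[n_2]\times\zoo$. These are the \emph{data parts}. Two data vertices are adjacent if and only if they are in different parts.

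The edges between parts $\alpha$ and $(\beta,t)$ are variable if $e=(\alpha,\beta)$ is an edge of $\Gamma$. Given $z$, we select the edge between $p'$ and $(p'',v)$ in these two parts if and only if bit $t$ of $z_{e,(p',p'')}$ equals $v$. All other edges of the template are fixed.

Say that $\tau$ \emph{uses} the parts $\alpha$ and $(\beta,t)$ for all $(\alpha,\beta)\in\mathcal M_\tau$ and $t\in[4Y]$. Every $\tau$ uses the same number $k_1$ of parts.

\smallskip
\emph{Control vertices.} Let $\mathcal V_\tau$ be a circuit of fan-in at most $2$ whose inputs are one label for each part used by $\tau$, together with a string $\xi$. For each $h\in[w]$, it checks that the labels belonging to the $h$-th group agree on a single address $p_h=(p'_h,p''_h)$. For each edge of the group, it decodes the $4Y$ bits $v$ as a bin and extracts slot $\tau$. It adds these shares to obtain a bit $y_h$. Finally, it checks that $\mathcal V(p_1,y_1,\dots,p_w,y_w,\xi)=1$. Pad these circuits so that all of them have the same number $k_2=\log^{O(1)}n$ of gates, with $k_2$ greater than the total number of data parts.

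For each gate of each $\mathcal V_\tau$, add a \emph{control part}, as in the standard reduction to clique~\cite{Karp}. Its vertices are the assignments to that gate and its immediate predecessors that respect the gate's operation. At the output gate, we keep only the assignments with output $1$. Two control vertices are adjacent if and only if they belong to the same $\tau$, lie in different parts, and are consistent with each other. A control vertex of $\tau$ is adjacent to a data vertex if and only if $\tau$ uses the part of the data vertex and the assignment is consistent with its label. The total number of vertices is at most $n/16+\log^{O(1)}n\le n/8$.

\smallskip
\emph{Correctness.} Put $k_0=k_1+k_2$. A $k_0$-clique is too large to consist of data vertices alone, so it contains a control vertex of some $\tau$. It is then confined to the $k_2$ control parts of $\tau$ and the $k_1$ parts used by $\tau$, and it has exactly one vertex in each. Because $\mathcal M_\tau$ is induced, its variable edges are exactly those between parts $\alpha$ and $(\beta,t)$ with $(\alpha,\beta)\in\mathcal M_\tau$. In particular, $H$ is a $k_0$-template.

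The $k_0$-cliques for a given $\tau$ correspond to the inputs accepted by $\mathcal V_\tau$. The variable edges of such a clique are all selected if and only if, for every $h$ and every edge $e$ in the $h$-th group, the bits $v$ spell $z_{e,p_h}$. In that case $y_h=x^\tau_{p_h}$. Every choice of addresses $p_1,\dots,p_w$ can be realized by labels of this kind. Therefore, on the edges selected by $z$,
\begin{equation}\label{eq:or}
\CL_H=f(x^1)\vee\dots\vee f(x^Y).
\end{equation}

\smallskip
\emph{Lower bound.} Put $D=c_0T^2YN/288$, which is $\Omega(n^2)$ by \eqref{eq:size}. Suppose that a polynomial $P$ of degree at most $D$ approximates $\CL_H$ within $1/3$. For $u\in\zoo^Y$, draw $x^\tau\sim\mu_{u_\tau}$ independently, encode these inputs, and let $Q(u)$ be the expected value of $P$. By \eqref{eq:or},
\[
|Q(u)-\OR_Y(u)|\le\frac13+\frac YN\le\frac25.
\]

Consider one monomial of $P$. It depends on at most $D$ bits of $z$, which open at most $3D/Y$ bins in the sense of Lemma~\ref{lem:bins}. Call an address $p$ \emph{heavy} if more than $c_0T^2$ of the bins $(e,p)$ are open, and \emph{light} otherwise. There are at most $3D/(c_0T^2Y)=N/96$ heavy addresses.

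At a light address $p$, Theorem~\ref{thm:matchings} shows that $x^\tau_p$ is exposed for at most $Y^{1/3}$ indices $\tau$. Hence at most $96Y^{1/3}$ indices $\tau$ have more than $N/96$ exposed bits at light addresses. For every other $\tau$, at most $N/48$ bits of $x^\tau$ are exposed in total, and their distribution does not depend on $u_\tau$. So the expectation of the monomial depends on at most $96Y^{1/3}$ coordinates of $u$.

It follows that $\deg Q\le96Y^{1/3}$. Since $Y\ge\log n$, this contradicts Fact~\ref{fact:or} for large $n$.
\end{proof}

\subsection{Cliques of all sizes and quantum communication}
Theorems~\ref{thm:small} and~\ref{thm:large} follow from Theorems~\ref{thm:small-template} and~\ref{thm:large-template} by Lemma~\ref{lem:template}. So does Theorem~\ref{thm:cc}, because a constant number of repetitions reduces the error of a protocol from $1/3$ to $1/6$. The $O(n^2)$ upper bounds are trivial.

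\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $A,A'\ge1$. The function is nonconstant, so its approximate degree is at least $1$. By decreasing $c$, we may therefore assume that $n$ is large.

For $k\ge\log^{A'}n$, use Theorem~\ref{thm:large}. For smaller $k$, put $\delta=Ak^{-1/(3A')}$. Then $\delta\ge1/\sqrt{\log n}$ and $A\delta^{-2.71}\le k$. The approximate degree is at least $n^{2-2\delta}$, by Theorem~\ref{thm:small} with error $\frac12-\frac1n$ if $\delta\le1$, and trivially otherwise. Thus the theorem holds with $C=2A$ and any small enough $c\le1/(3A')$.
\end{proof}

\end{document}
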